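\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\ii}{\boldsymbol i}
\newcommand{\ve}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
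\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Large deviations for critical points]{Critical points of multidimensional random Fourier series: large deviations and Arnold's extremal problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Gaussian trigonometric polynomials on $\bT^m$ with frequencies in the dilate $\nu P$ of a symmetric convex body. We prove, in every dimension, that their numbers of critical points of the various indices satisfy a joint large deviation principle at speed $\nu^m$. The rate function is convex and has a single zero. When $P$ is a ball, the same rate function governs random sums of eigenfunctions on spheres and on all compact normal homogeneous spaces. The closure of its effective domain is the set of Morse vectors that can be realized asymptotically by real trigonometric polynomials. We also show that the Bernstein--Kouchnirenko bound $m!\vol(P)\nu^m$ is attained by real critical points up to $O(\nu^{m-1})$. Thus every density strictly between zero and the algebraic maximum has a finite exponential cost.
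\end{abstract}

\maketitle
\tableofcontents

\section{The main results}

\subsection{By way of motivation}
How many critical points can a real trigonometric polynomial have if its Newton polytope is prescribed? Questions of this kind recur in the late work of Arnold \cite{Ar1,Ar2}.

Let $P\subset\bR^m$ be a convex body, symmetric about the origin. Let $V_\nu\subset L^2(\bT^m)$ be the space of real trigonometric polynomials on $\bT^m=\bR^m/\bZ^m$ with frequencies in $\nu P\cap\bZ^m$. The Bernstein--Kouchnirenko theorem \cite{Be,Kou} says that $k$ Laurent polynomials with exponents in a convex body $\Delta\subset\bR^k$ have at most $k!\vol(\Delta)$ isolated common zeros in $(\bC^*)^k$, counted with multiplicity. Hence a function in $V_\nu$ has at most
\begin{equation}\label{BK}
K_\nu:=m!\vol(P)\,\nu^m
\end{equation}
nondegenerate critical points, \emph{real or complex}. Arnold's problem is to decide how many of them can be real.

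Nicolaescu \cite{N1} approached this problem by choosing the polynomial at random. He found that the expected number of real critical points is already of order $K_\nu$. For related Fourier series with smooth weights he later computed the variance and proved a central limit theorem \cite{N2,N3}. These results describe a window of width $\nu^{m/2}$ around the mean, whereas the extremal problem concerns deviations of order $\nu^m$.

The present paper describes the distribution on that larger scale, over the whole range from $0$ to $K_\nu$.

\subsection{The problem}
We treat two geometries at the same time.
\begin{itemize}
\item[(T)] $M=\bT^m$, the body $P$ is arbitrary, and $E_\nu=V_\nu$.
\item[(H)] $M=G/H$ is an $m$-dimensional \emph{normal homogeneous space}. This means that $G$ is a compact connected Lie group with a bi-invariant metric, $H$ is a closed subgroup, and $M$ has the quotient metric. The body $P$ is the unit ball, and $E_\nu$ is spanned by the real eigenfunctions of the Laplacian with eigenvalues $\leq(2\pi\nu)^2$.
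\end{itemize}
Case (H) includes round spheres, their products, projective spaces and compact connected Lie groups. In both cases we set
\[
N=N_\nu:=\vol(M)\,\nu^m .
\]
By Weyl's law, or by counting lattice points, $\dim E_\nu\sim\vol(P)N$. We give $E_\nu$ the $L^2$ inner product and let $X_\nu$ be a standard Gaussian vector in it. Thus $X_\nu$ is a Fourier sum with independent standard normal coefficients. In case (T) it is, up to a constant factor and the constant term, the random polynomial of \cite[\S1.1]{N3}.

For $F\in E_\nu$ let $Z_i(F)$ be the number of nondegenerate critical points of index $i$ on $M$. Define the \emph{normalized Morse vector}
\[
\bmu(F):=\frac{1}{\vol(M)K_\nu}\bigl(Z_0(F),\dotsc,Z_m(F)\bigr)\in\bR^{m+1}.
\]
On $\bR^{m+1}$ we use the $\ell^1$-norm, so $|\bmu(F)|$ is the normalized total number of critical points. We have $|\bmu(F)|\leq1$, by (\ref{BK}) in case (T) and by Lemma \ref{l:bez} in case (H). We want to know which values $\bmu$ can take for large $\nu$, and how likely each of them is.

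\subsection{Statements of the main results}
The first theorem solves the extremal problem asymptotically.

\begin{theorem}\label{t:1}
Let $Z_{\max}(\nu)$ be the largest number of critical points of a Morse function in $V_\nu$.
\begin{enumerate}
\item There is a constant $C=C(P)$ such that
\[
K_\nu-C\nu^{m-1}\leq Z_{\max}(\nu)\leq K_\nu,\qquad\forall\nu\geq1.
\]
\item If $m=2$ and $\nu P$ is a lattice polygon, then $Z_{\max}(\nu)=K_\nu$.
\end{enumerate}
\end{theorem}

The next two theorems are the main results.

\begin{theorem}\label{t:2}
There is a convex, lower semicontinuous function $I_P:\bR^{m+1}\to[0,\infty]$, depending only on $P$, with the following property. In both cases \textup{(T)} and \textup{(H)}, for every Borel set $S\subset\bR^{m+1}$,
\[
-\inf_{S^\circ}I_P\leq\liminf_{\nu\to\infty}\frac{\log\bP[\bmu(X_\nu)\in S]}{N_\nu}
\leq\limsup_{\nu\to\infty}\frac{\log\bP[\bmu(X_\nu)\in S]}{N_\nu}\leq-\inf_{\overline S}I_P .
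\]
In particular, all normal homogeneous spaces of dimension $m$ have the same rate function.
\end{theorem}

Let $\mathscr M(P)$ be the set of all limits of sequences $\bmu(f_k)$, where $f_k\in V_{\nu_k}$ is a Morse function on $\bT^m$ and $\nu_k\to\infty$. This compact set is defined without reference to probability.

\begin{theorem}\label{t:3}
\begin{enumerate}
\item The function $I_P$ vanishes at exactly one point $v_P$, and $\bE[\bmu(X_\nu)]\to v_P$.
\item The closure of $\{I_P<\infty\}$ is $\mathscr M(P)$. In particular, $\mathscr M(P)$ is convex.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:1}
Set $a_P=|v_P|$ and $J(a)=\inf\{I_P(v);\ |v|=a\}$. For every $a\in(0,1)\setminus\{a_P\}$ we have $0<J(a)<\infty$, and
\[
\begin{aligned}
\bP\bigl[\,|\bmu(X_\nu)|\geq a\,\bigr]&=e^{-(J(a)+o(1))N_\nu}&&\text{if }a>a_P,\\
\bP\bigl[\,|\bmu(X_\nu)|\leq a\,\bigr]&=e^{-(J(a)+o(1))N_\nu}&&\text{if }a<a_P.
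\end{aligned}
\]
In both geometries, the largest number of critical points of a Morse function in $E_\nu$ is $(1+o(1))\,m!\dim E_\nu$.
\end{corollary}

\begin{proof}
The map $v\mapsto|v|$ is linear on the positive orthant. By the contraction principle, $|\bmu(X_\nu)|$ satisfies a large deviation principle with the convex rate function $J$, whose only zero is $a_P$.

The set $\mathscr M(P)$ contains $0$, as the function $\sum_i\cos2\pi\theta_i$ shows. By Theorem \ref{t:1} it also contains a vector of norm $1$. So $J$ is finite on $(0,1)$. Being convex, it is continuous there and monotone on each side of $a_P$. This gives the two limits. The last assertion follows because $X_\nu$ is a.s.\ Morse for large $\nu$ and $J(a)<\infty$ for $a$ arbitrarily close to $1$.
\end{proof}

\begin{remark}
The vector $v_P$ is given by the Kac--Rice formula. For instance, $a_P=\sqrt{3/5}$ when $m=1$; see \cite{N1}. We obtain $I_P$ as a limit of Cram\'er transforms, see (\ref{Ipm}), and we have no closed formula for it. We treat only sharp spectral cutoffs. The Schwartz weights of \cite{N3} are not covered.
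\end{remark}

\subsection{Outline of proofs}
The main difficulty is to bound the number of critical points from above when the function is atypical. A small perturbation preserves the well-conditioned critical points, but it gives no direct information about the others.

We therefore follow the \emph{complex} critical points along with the real ones. If the well-conditioned ones nearly exhaust the bound (\ref{BK}), then there is little room for any others. Proposition \ref{p:key} says that they do so, outside an event of probability $e^{-L\nu^m}$ with $L$ as large as we please. Its proof, in Appendix \ref{s:key}, has four steps.
\begin{enumerate}
\item Every subspace of $V_\nu$ of small relative codimension contains a polynomial with nearly $K_\nu$ well-conditioned critical points. This uses Theorem \ref{t:1}.
\item A Remez inequality for suitable eliminants extends this property to most points of a parallel affine subspace.
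\item Conditioning on critical points and on the Hessians at those points produces Gaussian measures on such affine subspaces. This controls moments of order $\asymp\nu^m$ and gives an exponential bound. The exponent does not deteriorate when we add a deterministic function of polynomial size.
\item Splitting the Gaussian vector into independent pieces of very different sizes lets us apply that bound any number of times.
\end{enumerate}
Given Proposition \ref{p:key}, we cut $M$ into small cubes and compare $X_\nu$ with independent random trigonometric polynomials of fixed degree, one for each cube. Theorem \ref{t:2} then follows from Cram\'er's theorem.

\subsection{Related results}
For critical points in dimension $m\geq2$, laws of large numbers and central limit theorems appear in \cite{FN,N3}, and finiteness of all moments in \cite{AL,GS}. The strongest concentration estimate we know in the literature is due to Ancona, Gass, Letendre and Stecconi \cite{AGLS}. For a large class of fields they show that deviations of the order of the volume have probability smaller than any negative power of the volume.

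In dimension one, exponential concentration of the number of zeros was proved by Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} for stationary processes, and by Nguyen and Zeitouni \cite{NZ} for trigonometric polynomials. Feldheim, Feldheim and Priya \cite{FFP} found a transition in the overcrowding probability at the density set by the edge of the spectrum. Here $K_\nu$ plays that role.

The combination of stability with Gaussian isoperimetry, which we use for Theorem \ref{t:3}(1), is due to Nazarov and Sodin \cite{NS}. Gayet and Welschinger \cite{GW} showed that nearly maximal real curves are exponentially rare, for a different Gaussian measure.

The second step in the proof of Theorem \ref{t:1}(1) is Viro's patchworking \cite{Vi}, which was adapted to critical points by Shustin \cite{Sh}. Patchworking produces asymptotically maximal objects in $(\bR^*)^m$; see \cite{Ber,IV}. It does not apply directly to the compact torus. We get there by passing to lowest Taylor monomials, a device from the theory of Newton--Okounkov bodies \cite{KK,Ok}.

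\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{t:1}}
The upper bound is (\ref{BK}). Morse functions are dense in $V_\nu$ once the frequencies span $\bR^m$, and nondegenerate critical points survive small perturbations. So it suffices to produce nondegenerate critical points. In part (1) we may take $\nu$ large. Choose an integer $R=O(\nu)$ with $\nu P\subset[-R,R]^m$.

\smallskip\noindent\textbf{Step 1. Reduction to ordinary polynomials.}
Fix $\omega\in(0,\infty)^m$ with rationally independent coordinates, and order the monomials $x^\alpha$ by $\lan\omega,\alpha\ran$. Let $\Gamma$ be the set of exponents of the lowest Taylor monomials at $0$ of the nonzero elements of $V_\nu$. By Gaussian elimination,
\[
\#\Gamma=\dim V_\nu=\vol(P)\nu^m+O(\nu^{m-1}).
\]
Since $V_\nu$ is closed under differentiation, $\alpha\in\Gamma$ and $\alpha_i>0$ imply $\alpha-e_i\in\Gamma$. The space $V_\nu$ is annihilated by $\prod_{|k|\leq R}(\partial_i-2\pi\ii k)$, so $(2R+1)e_i\notin\Gamma$. Hence $\Gamma\subset[0,2R]^m$.

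For $\alpha\in\Gamma$ choose $f_\alpha\in V_\nu$ with lowest term $x^\alpha$. As $t\searrow0$,
\[
t^{-\lan\omega,\alpha\ran}f_\alpha(t^{\omega_1}x_1,\dotsc,t^{\omega_m}x_m)\to x^\alpha\quad\text{in }C^2_{\rm loc}(\bR^m).
\]
So if a real polynomial with exponents in $\Gamma$ has $d$ nondegenerate critical points in $\bR^m$, then some element of $V_\nu$ has $d$ nondegenerate critical points near $0\in\bT^m$.

\smallskip\noindent\textbf{Step 2. Patchworking.}
Consider the cubes $\alpha-[0,1]^m$, where $\alpha\in\Gamma$ satisfies $\alpha_i\geq2$ and $|\alpha_i-\alpha_j|\geq2$ for all $i$ and all $j\neq i$. There are $\#\Gamma-O(\nu^{m-1})$ of them. Their vertices belong to $\Gamma$, and they miss the hyperplanes $x_i=0$ and $x_i=x_j$.

The hyperplanes $x_i-x_j\in\bZ$ cut each cube into $m!$ unimodular simplices. We identify a simplex $\sigma$ with its vertex set. No facet of $\sigma$ spans a hyperplane through the origin. So the barycentric coordinates $(b_\alpha)_{\alpha\in\sigma}$ of the origin are all nonzero.

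Let $g_\sigma(y)=\sum_{\alpha\in\sigma}y^\alpha$. By unimodularity there are $y\in(\bR^*)^m$ and $c\neq0$ with $y^\alpha=cb_\alpha$ for all $\alpha\in\sigma$. This $y$ is a critical point of $g_\sigma$, because $\sum b_\alpha\alpha=0$. The Hessian there, in logarithmic coordinates, is $c\sum b_\alpha\alpha\alpha^\top$. It is invertible, because the matrix
\[
\sum_{\alpha\in\sigma}b_\alpha\binom1\alpha\binom1\alpha^{\!\top}
=\begin{pmatrix}1&0\\0&\sum b_\alpha\alpha\alpha^\top\end{pmatrix}
\]
is congruent to $\operatorname{diag}(b_\alpha)$.

Put $\psi(\alpha)=\sum_uu(\alpha)^2$, where $u$ runs over the linear forms $x_i$ and $x_i-x_j$, $i<j$. On $\sigma$ each $u$ takes two consecutive integer values $c_u,c_u+1$. The function $\sum_u(u-c_u)(u-c_u-1)$ is nonnegative on $\bZ^m$ and vanishes there exactly on $\sigma$. It has the form $\psi(\alpha)-\lan a,\alpha\ran-a_0$. Thus $\sigma$ is the set of lattice minimizers of $\psi-\lan a,\cdot\ran$, and different simplices give different vectors $a$.

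Let $g_s(x)=\sum_{\alpha\in\Gamma}s^{\psi(\alpha)}x^\alpha$. Then
\[
s^{-a_0}g_s(s^{-a_1}y_1,\dotsc,s^{-a_m}y_m)\to g_\sigma(y)\quad\text{as }s\searrow0 .
\]
For small $s$, each simplex therefore contributes a nondegenerate real critical point of $g_s$. These points are distinct because their scales are different. Their number is $m!\,\#\Gamma-O(\nu^{m-1})$, which proves (1).

\smallskip\noindent\textbf{Step 3. Lattice polygons.}
A symmetric lattice polygon is a sum of segments $[-k_j/2,k_j/2]$, with $k_j\in\bZ^2$ primitive and all sums $\sum\pm k_j/2$ integral. The function
\[
f(\theta)=\prod_j\sin\pi\bigl(\lan k_j,\theta\ran-c_j\bigr)
\]
thus belongs to $V_\nu$. For generic $c_j$, its zero set is an arrangement of closed geodesics with $\sum_{i<j}|\det(k_i,k_j)|=\vol(\nu P)$ double points. Each of them is a nondegenerate saddle.

The complementary regions are convex polygons. By Euler's formula there are $\vol(\nu P)$ of them. On each region $\log|f|$ has negative definite Hessian, so $f$ has a nondegenerate extremum there. This gives $2\vol(\nu P)=K_\nu$ critical points. \qed

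\subsection{Regular critical points}
We extend the elements of $V_\nu$ holomorphically to $\bT^m_\bC=\bC^m/\bZ^m\cong(\bC^*)^m$. For large $\nu$ the set
\[
\{(f,z)\in(V_\nu\otimes\bC)\times\bT^m_\bC;\ \nabla f(z)=0\}
\]
is a vector bundle over $\bT^m_\bC$, of total dimension $\dim V_\nu$. Its projection to $V_\nu\otimes\bC$ is a local isomorphism exactly where $\nabla^2f(z)$ is invertible. Over some nonempty Zariski open set $\Omega_\nu$ this projection is a finite unramified covering, of degree $d_\nu$.

The set $\Omega_\nu\cap V_\nu$ is open, dense and of full measure in $V_\nu$. Since $Z_{\max}(\nu)\leq d_\nu\leq K_\nu$, Theorem \ref{t:1} gives
\begin{equation}\label{dnu}
d_\nu\sim K_\nu .
\end{equation}

Let $A\geq4$. A critical point $z\in\bT^m_\bC$ of $f\in V_\nu$ is called \emph{$A$-regular} if, for all $i$,
\[
|\im z_i|<A\,\frac{\log\nu}{\nu},\qquad \dist(\re z_i,\bZ)>\frac1A,\qquad|\det\nabla^2f(z)|>\nu^{-A}.
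\]
We denote by $R_A(f)$ the number of such points. It is nondecreasing in $A$ and lower semicontinuous in $f$.

\begin{proposition}\label{p:key}
Let $\xi_\nu$ be a standard Gaussian vector in $V_\nu$. For all $\ve,L>0$ there is an $A$ such that, for all large $\nu$,
\[
\bP\bigl[\,R_A(\xi_\nu)<(1-\ve)K_\nu\,\bigr]\leq e^{-L\nu^m}.
\]
\end{proposition}

The proof is in Appendix \ref{s:key}. We regard regular critical points as points of
\[
D_A=D_A(\nu):=\Bigl\{z\in\bC^m;\ \tfrac1{2A}<\re z_i<1-\tfrac1{2A},\ |\im z_i|<2A\tfrac{\log\nu}\nu,\ \forall i\Bigr\}.
\]
By the Cauchy--Schwarz inequality, for large $\nu$,
\begin{equation}\label{sup}
\sup_{D_A}|\partial^\alpha f|\leq\nu^{C(A)}\|f\|,\qquad f\in V_\nu,\ |\alpha|\leq3 .
\end{equation}

\begin{lemma}\label{l:pert}
For every $A$ there is a $B=B(A)$ such that the following holds for large $\nu$. Let $f\in V_\nu$ satisfy $\|f\|\leq\nu^A$. Let $u$ be holomorphic on $D_A$ and real at real points, with $\sup_{D_A}|u-f|\leq\nu^{-B}$.

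Then there is an injection from the $A$-regular critical points of $f$ to the nondegenerate critical points of $u$ in $D_A$. It sends nonreal points to nonreal points, and real points to real points of the same index. If $u\in V_\nu$, then $R_{2A}(u)\geq R_A(f)$.
\end{lemma}

\begin{proof}
Let $z$ be $A$-regular and put $\mathsf H=\nabla^2f(z)$. By (\ref{sup}), $\|\mathsf H^{-1}\|\leq\nu^{C}$. So there is a radius $\rho=\nu^{-C'}$, with $C'=C'(A)$, such that $\overline B(z,3\rho)\subset D_A$ and $\|\mathsf H^{-1}\nabla^2f-1\|\leq\frac1{8m}$ on that ball. Then $z$ is the only critical point of $f$ in the ball. Hence the balls $\overline B(z,\rho)$ attached to different regular points are disjoint.

If $B$ is large, Cauchy's estimates give $\|\mathsf H^{-1}\nabla^2u-1\|\leq\frac1{4m}$ on $\overline B(z,\rho)$, and $|\mathsf H^{-1}\nabla u(z)|\leq\rho/2$. The map $y\mapsto y-\mathsf H^{-1}\nabla u(y)$ is then a contraction of $\overline B(z,\rho)$. So $u$ has a unique critical point $z'$ in this ball, and $|\det\nabla^2u(z')|\geq\frac12|\det\mathsf H|$.

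If $z$ is real, then $z'$ is real by uniqueness. The index is unchanged, since the segment from $\mathsf H$ to $\nabla^2u(z')$ consists of invertible matrices. If $z$ is not real, then $\bar z$ is another regular point. So $\overline B(z,\rho)$ is disjoint from its conjugate and contains no real point.
\end{proof}

\subsection{A technical interlude}
In case (H) let $M_\bC=G_\bC/H_\bC$. This is a smooth affine variety which complexifies $M$, and its ring of regular functions is $\bigcup_\nu E_\nu\otimes\bC$. The next lemma is the analogue of (\ref{BK}). Its proof is the classical comparison of an intersection number with a Hilbert function; compare \cite{KK}.

\begin{lemma}\label{l:bez}
In case \textup{(H)}, a function $F\in E_\nu$ has at most $\vol(M)K_\nu$ nondegenerate critical points on $M_\bC$.
\end{lemma}

\begin{proof}
Let $\widetilde E_\nu$ be the sum of the irreducible $G$-modules of regular functions whose weights all have length $\leq2\pi\nu$. Then $\widetilde E_\nu\widetilde E_{\nu'}\subset\widetilde E_{\nu+\nu'}$. On a module of highest weight $\lambda$ the Laplacian acts by $|\lambda|^2+2\lan\lambda,\varrho\ran$, where $\varrho$ is half the sum of the positive roots. Hence $E_\nu\subset\widetilde E_\nu\subset E_{\nu+C}\otimes\bC$.

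Let $z_1,\dotsc,z_d$ be distinct nondegenerate critical points of $F$. Choose $m$ elements of the Lie algebra of $G$ whose vector fields are independent at all these points. The derivatives $u_1,\dotsc,u_m\in E_\nu$ of $F$ along these fields are local coordinates centered at each $z_a$. Choose regular functions $p_a$ with $p_a(z_b)=\delta_{ab}$.

The functions $p_au^\alpha$ are linearly independent. Indeed, suppose a linear combination of them has a nonzero coefficient at $(a,\alpha)$, with $|\alpha|$ minimal. Then its Taylor expansion at $z_a$ has a nonzero term of degree $|\alpha|$. Therefore
\[
d\binom{k+m}{m}\leq\dim E_{k\nu+C'},
\]
with $C'$ independent of $k$. Let $k\to\infty$ and use Weyl's law.
\end{proof}

\begin{lemma}\label{l:dom}
Let $0<\delta<1$, and let $S:U\to W$ be a linear map of Euclidean spaces with $\|S\|^2\leq1-\delta^2$. Let $\xi,\eta$ be independent standard Gaussian vectors in $U,W$. Then the law of $S\xi+\delta\eta$ has density at most $\delta^{-(\dim W-\tr SS^*)}$ with respect to the law of $\eta$.
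\end{lemma}

\begin{proof}
The covariance $\Sigma=SS^*+\delta^2$ satisfies $\Sigma\leq1$, so the density is at most $(\det\Sigma)^{-1/2}$. For each eigenvalue $t$ of $SS^*$ we have $t+\delta^2\geq t+(1-t)\delta^2\geq\delta^{2(1-t)}$.
\end{proof}

We will also use a standard form of propagation of smallness. There are $C>0$ and $\vartheta\in(0,1)$, depending only on $m$, with the following property. If $u$ is holomorphic on the polydisc $\mathbb D_4\subset\bC^m$ of radius $4$, then
\begin{equation}\label{small}
\sup_{\mathbb D_1}|u|\leq C\,\|u\|_{L^2([-2,2]^m)}^{\vartheta}\,\|u\|_{L^2(\mathbb D_4)}^{1-\vartheta}.
\end{equation}
To see this, normalize the last norm to be $1$. Then $u$ and $\nabla u$ are bounded on $\mathbb D_3$. So the supremum of $|u|$ on $[-2,2]^m$ is bounded by a constant times a positive power of its $L^2$-norm there. Now apply the two-constants theorem in each variable in turn.

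\subsection{Cutting $M$ into tiles}
We include case (T) in the group notation by taking $G=\bT^m$ and $H=0$. We introduce a second large parameter $\ell$. The phrase ``for large $\ell$ and $\nu$'' means for $\ell\geq\ell_0$ and $\nu\geq\nu_0(\ell)$. The symbol $o(1)$ refers to $\nu\to\infty$ with $\ell$ fixed. We use one of the two scales
\[
q=q_\pm:=\frac{\nu}{\ell\pm\sqrt\ell}.
\]

Let $Y_1,\dotsc,Y_m$ be an orthonormal basis of $\mathfrak h^\perp\subset\mathfrak g$. For $\gamma\in G$, the map $x\mapsto\gamma\exp(x\cdot Y)H$ gives normal coordinates at $\gamma H$. Let $Q=(0,1)^m$. Choose $\gamma_1,\dotsc,\gamma_n\in G$, with $n\sim\vol(M)q^m$, so that the charts
\[
c_j(x)=\gamma_j\exp(x\cdot Y/q)H
\]
map $Q$ onto pairwise disjoint \emph{tiles}.

Such a choice exists. Fill most of $M$ with finitely many disjoint small cubes in normal coordinates. In each cube take $\gamma_j=\gamma\exp(p_j\cdot Y)$, with $p_j$ running over a grid of mesh slightly larger than $1/q$. Then let the size of the cubes, the uncovered volume and the relative excess of the mesh tend to $0$ slowly.

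Note that $n\ell^m/N\to(1\pm\ell^{-1/2})^{-m}$. For a function $F$ on $M$ put
\[
F^j:=q^{-m/2}F\circ c_j .
\]
Then $\sum_j\|F^j\|_{L^2(Q)}^2\leq(1+o(1))\|F\|^2$. On the ball $|x|\leq\sqrt q$ each $c_j$ is nearly a homothety of ratio $1/q$. Since the tiles are disjoint,
\begin{equation}\label{overlap}
\sum_{(j,x):\ c_j(x)=p,\ |x|\leq\sqrt q}\lan x\ran^{-4m}\leq C,\qquad\forall p\in M .
\end{equation}

\begin{lemma}\label{l:tile}
Fix $A$ and put $r=2A\ell^{-1}\log\ell$. The following hold for large $\ell$ and $\nu$ and all $F\in E_\nu$.
\begin{enumerate}
\item $F^j$ is entire and bounded on $\bR^m$, and its Fourier transform is supported in $(\nu/q)P$.
\item $\sum_j\int_{\bR^m}\lan x\ran^{-4m}|F^j|^2\,dx\leq C\|F\|^2$.
\item $\sum_j\|F^j\|^2_{L^2(Q+\ii[-4r,4r]^m)}\leq\ell^{C(A)}\|F\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $F$ to $G$, and let $\partial_Y$ be the left invariant derivative along $Y\in\mathfrak g_\bC$. The Laplacian is the Casimir operator. So for real $Y$ the operator $\partial_Y$ is skew-adjoint, of norm at most $2\pi\nu|Y|$, on the sum of the eigenspaces of $G$ with eigenvalues $\leq(2\pi\nu)^2$.

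(1) This is clear in case (T). In case (H) we have $F^j(z)=q^{-m/2}(e^{\partial_{z\cdot Y}/q}F)(\gamma_j)$, which is $O(e^{2\pi\nu|\im z|/q})$ as a function of $z$. Apply the Paley--Wiener--Schwartz theorem.

(2) On $|x|\leq\sqrt q$ use (\ref{overlap}). By homogeneity $\sup|F|^2\leq C\nu^m\|F\|^2$. So the remaining part is at most $C\nu^mq^{-3m/2}\|F\|^2=o(1)\|F\|^2$.

(3) Let $|\nabla^kF|^2$ be the sum of the squares of all $k$-fold left invariant derivatives of $F$ along an orthonormal basis of $\mathfrak g$. This function descends to $M$, and $\||\nabla^kF|\|\leq(C\nu)^k\|F\|$.

For $x\in Q$ and $y\in[-4r,4r]^m$ we can write $\exp((x+\ii y)\cdot Y/q)=\exp(x\cdot Y/q)\exp(w)$, with $w\in\mathfrak g_\bC$ and $|w|\leq Cr/q$. Taylor's formula gives
\[
|F^j(x+\ii y)|\leq q^{-m/2}F^*(c_j(x)),\qquad F^*:=\sum_{k\geq0}\frac{(Cr/q)^k}{k!}|\nabla^kF| .
\]
Finally, $\|F^*\|\leq e^{Cr\nu/q}\|F\|\leq\ell^{C(A)}\|F\|$.
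\end{proof}

Let $\bV=(V_\ell)^n$ and $Q'=[\ell^{-1/4},1-\ell^{-1/4}]^m$. For $\bg=(g_j)\in\bV$ set
\[
\overline\bmu(\bg):=\frac1n\sum_j\bmu(g_j),\qquad
d(F,\bg):=\Bigl(\frac1n\sum_j\|F^j-g_j\|^2_{L^2(Q')}\Bigr)^{1/2}.
\]
Here $\bmu(g_j)$ is the Morse vector of $g_j$ on $\bT^m$, divided by $K_\ell$. The quantity $d$ is a seminorm of the pair $(F,\bg)$, and
\begin{equation}\label{semi}
d(F,\bg)\leq n^{-1/2}\bigl(2\|F\|+\|\bg\|\bigr).
\end{equation}

Fix $\ve\in(0,\frac1{10})$ and $A\geq m+4$. We call $\bg$ \emph{admissible} if $\|\bg\|^2\leq\ell^An$ and $R_A(g_j)\geq(1-\ve)K_\ell$ for all but at most $\ve n$ indices $j$.

\begin{lemma}\label{l:count}
There is a $b=b(A)$ such that the following holds for large $\ell$ and $\nu$. If $\bg$ is admissible, $F\in E_\nu$, $\|F\|^2\leq4\ell^An$ and $d(F,\bg)\leq\ell^{-b}$, then
\[
|\bmu(F)-\overline\bmu(\bg)|<10\ve .
\]
\end{lemma}

\begin{proof}
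By Markov's inequality and Lemma \ref{l:tile}(3), at least $(1-2\ve)n$ indices $j$ satisfy
\begin{gather*}
R_A(g_j)\geq(1-\ve)K_\ell,\qquad\|g_j\|\leq\ell^A,\\
\|F^j-g_j\|_{L^2(Q')}\leq\ell^{1-b},\qquad\|F^j-g_j\|_{L^2(Q+\ii[-4r,4r]^m)}\leq\ell^{C(A)}.
\end{gather*}
For these $j$ apply (\ref{small}), rescaled by $r$, around the real points of $D_A(\ell)$. If $b$ is large in terms of $A$, we get $|F^j-g_j|\leq\ell^{-B(A)}$ on $D_A(\ell)$. Lemma \ref{l:pert} then matches the regular critical points of $g_j$ with nondegenerate critical points of $F$ in $c_j(D_A)\subset M_\bC$. The matching preserves reality and index.

The sets $c_j(D_A)$ are pairwise disjoint. Indeed, $c_j(z)$ is within $O(r/q)$ of $c_j(\re z)$, while the tile $c_j(Q)$ contains the ball of radius $1/(4Aq)$ about that point. So at least $(1-3\ve)nK_\ell$ distinct critical points of $F$ are matched.

The ratio of $nK_\ell$ to $\vol(M)K_\nu$ is within $\ve$ of $1$. By (\ref{BK}) or Lemma \ref{l:bez}, at most $4\ve\vol(M)K_\nu$ nondegenerate critical points of $F$ are unmatched. The $g_j$ have at most $3\ve nK_\ell$ unmatched ones altogether. The change of normalization contributes at most another $\ve$.
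\end{proof}

\begin{lemma}\label{l:trans}
Fix $s\geq1$. The following hold for large $\ell$ and $\nu$.
\begin{itemize}
\item If $q=q_-$, there is a linear map $\mathscr L:E_\nu\to\bV$ with $d(F,\mathscr LF)\leq\ell^{-s}n^{-1/2}\|F\|$.
\item If $q=q_+$, there is a linear map $\mathscr T:\bV\to E_\nu$ with $d(\mathscr T\bg,\bg)\leq\ell^{-s}n^{-1/2}\|\bg\|$.
\end{itemize}
Each map has norm at most $1+o(1)$. The square of its Hilbert--Schmidt norm is at least the dimension of its target minus $C\ell^{-1/4}N$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$, $\chi=1$ on $Q'$, and $|\partial^\alpha\chi|\leq C_\alpha\ell^{|\alpha|/4}$. Then
\begin{equation}\label{chi}
|\partial^\alpha\widehat\chi(\eta)|\leq C_{\alpha,t}\,(1+\ell^{-1/4}|\eta|)^{-t},\qquad\forall\alpha,t .
\end{equation}
Below, $\beta$ is an even smooth cutoff whose derivatives are bounded uniformly in $\ell$, and $\beta(D)$ is the corresponding Fourier multiplier.

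\smallskip\noindent\emph{The map $\mathscr L$.}
View $\chi F^j$ as a function on $\bT^m$, and let $(\mathscr LF)_j$ be its orthogonal projection to $V_\ell$. The norm bound is clear.

Take $\beta=1$ on $(\ell-\frac34\sqrt\ell)P$, with support in $(\ell-\frac12\sqrt\ell)P$. By Lemma \ref{l:tile}(1), the $k$-th Fourier coefficient of $\chi F^j$ equals $\int F^jh_k$, where $h_k=\beta(D)(\chi e^{-2\pi\ii\lan k,\cdot\ran})$. A frequency $k\notin\ell P$ is at distance at least $c\sqrt\ell$ from the support of $\beta$. So (\ref{chi}) gives $\sum_{k\notin\ell P}\|\lan x\ran^{2m}h_k\|^2=O(\ell^{-\infty})$. By Lemma \ref{l:tile}(2),
\[
\sum_j\|\chi F^j-(\mathscr LF)_j\|^2=O(\ell^{-\infty})\|F\|^2 .
\]
This proves the bound on $d$. The variance of $X_\nu$ at each point is $\dim E_\nu/\vol(M)$. Therefore
\[
\bE\|\mathscr LX_\nu\|^2\geq(1-C\ell^{-1/4})\dim E_\nu\geq\dim\bV-C\ell^{-1/4}N .
\]

\smallskip\noindent\emph{The map $\mathscr T$.}
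For functions $u_j$ supported in $|x|\leq\sqrt q$, put $\mathscr U(u_j)=\sum_jq^{m/2}u_j\circ c_j^{-1}$. By (\ref{overlap}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{U}
\|\mathscr U(u_j)\|^2\leq C\sum_j\|\lan x\ran^{2m}u_j\|^2 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $E_\nu$, and define $\mathscr T\bg=\Pi\,\mathscr U(\chi g_j)$. Since the tiles are disjoint, $\|\mathscr U(\chi g_j)\|^2=(1+o(1))\sum\|\chi g_j\|^2$ and $d(\mathscr U(\chi g_j),\bg)=0$. For standard Gaussian $\bg$ we have $\bE\sum\|\chi g_j\|^2=\dim\bV\int\chi^2$. So all the assertions follow from
\begin{equation}\label{quasi}
\|(1-\Pi)\,\mathscr U(\chi g_j)\|\leq\bigl(O(\ell^{-\infty})+o(1)\bigr)\|\bg\| .
\end{equation}

To prove this, take $\beta=1$ on $(\ell+\frac14\sqrt\ell)P$, with support in $(\ell+\frac12\sqrt\ell)P$. Put $w_j=\beta(D)(\chi g_j)$. By (\ref{chi}), $\|\lan x\ran^{2m}(\chi g_j-w_j)\|=O(\ell^{-\infty})\|g_j\|$. Let $\zeta(x)=\zeta_0(x/\sqrt q)$, where $\zeta_0$ is a cutoff supported in the unit ball and equal to $1$ near $0$. By (\ref{U}) it suffices to show that $\|(1-\Pi)\mathscr U(\zeta w_j)\|=o(1)\|\bg\|$. Note that the $w_j$ lie in a finite dimensional space of Schwartz functions which does not depend on $\nu$.

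In case (T), remove $\zeta$ and periodize. This changes $\mathscr U(\zeta w_j)$ by $o(1)\|\bg\|$ and produces a function with frequencies in $q(\ell+\frac12\sqrt\ell)P\subset\nu P$.

In case (H), the coefficients of $q^{-2}\Delta$ in the chart $c_j$ converge to the Euclidean ones, with all derivatives, uniformly on $|x|\leq\sqrt q$. For each fixed $k$, (\ref{U}) therefore gives
\[
\begin{aligned}
\|(1-\Pi)\mathscr U(\zeta w_j)\|&\leq(2\pi\nu)^{-2k}\|\Delta^k\mathscr U(\zeta w_j)\|\\
&\leq\Bigl(C_\ell\,k^{2m}\Bigl(\frac{\ell+\frac12\sqrt\ell}{\ell+\sqrt\ell}\Bigr)^{2k}+o(1)\Bigr)\|\bg\| .
\end{aligned}
\]
Let $\nu\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Comparison with independent tori}
Let $\bxi$ be a standard Gaussian vector in $\bV$, independent of $X=X_\nu$. Its components are $n$ independent copies of $\xi_\ell$. We write $S^\rho$ for the open $\rho$-neighborhood of a set $S$.

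\begin{proposition}\label{p:comp}
Fix $\ve\in(0,\frac1{10})$. The following hold for large $\ell$ and $\nu$ and all Borel sets $S\subset\bR^{m+1}$.
\begin{enumerate}
\item Fix any $A\geq m+4$. If $q=q_+$, then
\[
\bP\bigl[\,\bxi\text{ is admissible},\ \overline\bmu(\bxi)\in S\,\bigr]\leq2e^{\ve N}\,\bP\bigl[\bmu(X)\in S^{10\ve}\bigr].
\]
\item Fix $L>0$ and a sufficiently large $A=A(\ve,L)$. For either choice of $q$, the vector $\bxi$ is admissible with probability at least $1-e^{-(L+1)N}$.
\item With $L,A$ as in \textup{(2)} and $q=q_-$,
\[
\bP\bigl[\bmu(X)\in S\bigr]\leq e^{\ve N}\,\bP\bigl[\overline\bmu(\bxi)\in S^{10\ve}\bigr]+e^{-LN}.
\]
Moreover, with probability at least $1-e^{-LN}$, we have $\|X\|^2\leq\ell^An$ and there is an admissible $\bg$ with $d(X,\bg)\leq\frac12\ell^{-b}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $E_\nu$ and $\bV$ have dimension $O(\ell^mn)$, and $\ell^mn\asymp N$. The tail bound for the $\chi^2$ distribution gives
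\begin{equation}\label{chisq}
\bP[\|X\|^2>\ell^An]+\bP[\|\bxi\|^2>\ell^An]\leq e^{-\ell N}.
\end{equation}
Apply Proposition \ref{p:key} in degree $\ell$, with exponent $L'$. The probability that more than $\ve n$ components of $\bxi$ have $R_A<(1-\ve)K_\ell$ is then at most $2^ne^{-\ve L'n\ell^m}$. Taking $L'$ large proves (2).

Put $s=b+A$ and $\delta=\ell^{-s}$. By Lemmas \ref{l:dom} and \ref{l:trans}, the vectors
\[
F=(1-\delta)\mathscr T\bxi+\delta X\quad(q=q_+),\qquad \bg=(1-\delta)\mathscr LX+\delta\bxi\quad(q=q_-)
\]
have densities at most $\exp(Cs\ell^{-1/4}N\log\ell)\leq e^{\ve N}$ with respect to the laws of $X$ and $\bxi$, respectively.

Suppose that $\|X\|^2,\|\bxi\|^2\leq\ell^An$. Then $\|F\|^2\leq4\ell^An$. By Lemma \ref{l:trans} and (\ref{semi}), both $d(F,\bxi)$ and $d(X,\bg)$ are at most $C\delta\ell^{A/2}\leq\frac12\ell^{-b}$.

For (1), the event $\|X\|^2\leq\ell^An$ is independent of $\bxi$ and has probability at least $\frac12$. On its intersection with the event on the left side of (1), Lemma \ref{l:count} gives $\bmu(F)\in S^{10\ve}$. Now use the density bound for $F$.

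For (3), the vector $\bg$ fails to be admissible with probability at most $e^{\ve N}e^{-(L+1)N}$. Together with (\ref{chisq}) this gives the last assertion. Outside the exceptional event, Lemma \ref{l:count} gives $|\bmu(X)-\overline\bmu(\bg)|<10\ve$. Now use the density bound for $\bg$.
\end{proof}

\subsection{Proof of Theorem \ref{t:2}}
The argument follows the method of exponential approximations \cite[\S4.2.2]{DZ}. Define the convex functions
\[
I_\ell(v):=\ell^{-m}\sup_{t\in\bR^{m+1}}\bigl(\lan t,v\ran-\log\bE\,e^{\lan t,\bmu(\xi_\ell)\ran}\bigr).
\]
By Cram\'er's theorem \cite[Thm.~2.2.30]{DZ}, for fixed $\ell$ the averages $\overline\bmu(\bxi)$ satisfy a large deviation principle with speed $n\ell^m$ and rate $I_\ell$. Set
\begin{equation}\label{Ipm}
I^-(v):=\sup_{\rho>0}\,\liminf_{\ell\to\infty}\,\inf_{B(v,\rho)}I_\ell,\qquad
I^+(v):=\sup_{\rho>0}\,\limsup_{\ell\to\infty}\,\inf_{B(v,\rho)}I_\ell .
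\end{equation}
These functions depend only on $P$. We have $I^-\leq I^+$, and $I^+$ is convex.

Suppose that $I^-(v)<\infty$. Take $L=I^-(v)+1$, any $\ve$, and $q=q_+$, so that $n\ell^m\leq N$ for large $\nu$. There are arbitrarily large $\ell$ with $\inf_{B(v,\ve)}I_\ell\leq I^-(v)+\ve$. For such $\ell$, Cram\'er's lower bound and Proposition \ref{p:comp}(1),(2) yield
\[
\liminf_{\nu\to\infty}\frac1N\log\bP\bigl[\bmu(X)\in B(v,11\ve)\bigr]\geq-I^-(v)-2\ve .
\]

Next let $0<L<I^+(v)$ and $q=q_-$, so that $n\ell^m\geq N$ for large $\nu$. For small $\ve$ there are arbitrarily large $\ell$ with $\inf_{B(v,12\ve)}I_\ell>L$. Cram\'er's upper bound and Proposition \ref{p:comp}(3) yield
\[
\limsup_{\nu\to\infty}\frac1N\log\bP\bigl[\bmu(X)\in B(v,\ve)\bigr]\leq-L+\ve .
\]

Letting $\ve\to0$ and $L\to I^+(v)$, we find that $I^-=I^+=:I_P$. Moreover, the lower and upper limits of $N^{-1}\log\bP[\bmu(X)\in B(v,\rho)]$ both tend to $-I_P(v)$ as $\rho\to0$. By \cite[Thm.~4.1.11]{DZ}, this implies that $I_P$ is lower semicontinuous, and it gives the large deviation bounds for open sets and for compact sets. The variables $\bmu(X)$ take values in a fixed compact set, so the theorem follows. \qed

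\subsection{Proof of Theorem \ref{t:3}}
(1) The function $I_P$ is lower semicontinuous and has infimum $0$ on the closed unit ball, so it has a zero. Suppose that $v$ and $v'$ are zeros. Fix $\ve$, and choose $A,\ell$ as in Proposition \ref{p:comp}(3) with $L=1$.

The subsets $\{\bmu\in B(v,\ve)\}$ and $\{\bmu\in B(v',\ve)\}$ of $E_\nu$ have Gaussian measure $e^{-o(N)}$. The number $\rho=\frac14\ell^{-b}\sqrt n$ is of order $\sqrt N$. By the Gaussian isoperimetric inequality \cite{Bo}, the $\rho$-neighborhoods of both sets have measure tending to $1$.

So some $F$ lies in both neighborhoods and satisfies the last assertion of Proposition \ref{p:comp}(3), with an admissible $\bg$. By (\ref{semi}), Lemma \ref{l:count} applies with this same $\bg$ to every function within distance $\rho$ of $F$. Hence both $v$ and $v'$ are within $11\ve$ of $\overline\bmu(\bg)$. Since $\ve$ is arbitrary, $v=v'$.

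The large deviation upper bound now shows that $\bmu(X_\nu)\to v_P$ in probability. These variables are bounded, so the means converge as well.

\smallskip
(2) If $I_P(v)<\infty$, then $v\in\mathscr M(P)$ by the large deviation lower bound in case (T).

Conversely, let $v\in\mathscr M(P)$ and fix $\ve$. By (\ref{dnu}) there are $r$ and $h\in V_r\cap\Omega_r$ with $|\bmu(h)-v|<\ve/2$ and $d_r>(1-\ve/2)K_r$. Put $p=\lfloor\ell/r\rfloor$ and $g(\theta)=h(p\theta)\in V_\ell$.

This polynomial has $p^md_r$ complex critical points. For large $\ell$ they satisfy $|\im z|=O(1/\ell)$ and $|\det\nabla^2g(z)|\geq1$. The proportion of them with $\dist(\re z_i,\bZ)\leq1/A$ for some $i$ is $O(1/A+1/p)$. So there is an $A$, independent of $\ell$, such that for large $\ell$
\[
R_A(g)\geq(1-\ve)K_\ell,\qquad\|g\|^2<\ell^A,\qquad|\bmu(g)-v|<\ve .
\]
Since $g$ is Morse, these inequalities hold on a neighborhood of $g$ in $V_\ell$. Let $\pi_\ell>0$ be its Gaussian measure.

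Fix a large $\ell$. Proposition \ref{p:comp}(1) gives
\[
\bP\bigl[\bmu(X)\in B(v,11\ve)\bigr]\geq\tfrac12e^{-\ve N}\pi_\ell^{\,n}\geq e^{-CN}.
\]
By the large deviation upper bound, $I_P$ is finite at some point of $\overline B(v,11\ve)$. \qed

\appendix
\section{Proof of Proposition \ref{p:key}}\label{s:key}

We write $V=V_\nu$, $K=K_\nu$, $d=d_\nu$ and $\Omega=\Omega_\nu$. All statements are for $\nu$ large in terms of the other parameters. We may assume that $\ve<1$.

\subsection*{Step 1. A good polynomial in every large subspace}

\begin{lemma}\label{l:start}
For every $\ve>0$ there are $\eta\in(0,\frac12\vol(P))$ and $A_0$ with the following property. Every linear subspace $E\subset V$ of codimension at most $\eta\nu^m$ contains a polynomial $g$ with $\|g\|\leq\nu$ and $R_{A_0}(g)\geq(1-\ve)K$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:1} we can fix $r$ and $h\in V_r$ with at least $(1-\ve/4)K_{r+1}$ nondegenerate real critical points. Put $q=\lfloor\nu/(r+1)\rfloor$, and let $\kappa\in(0,1)$ be a small constant. For $p\in V_{\kappa q}$ the product $p(\theta)h(q\theta)$ lies in $V$. The $p$ for which it lies in $E$ form a subspace $E'\subset V_{\kappa q}$ of codimension at most $\eta\nu^m$.

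Let $p$ be a standard Gaussian vector in $E'$, divided by $(\dim V_{\kappa q})^{1/2}$. Put $\tilde p(x)=p(x/q)$. Comparing with the Gaussian vector in all of $V_{\kappa q}$, we get
\[
\bE\,\tilde p(x)^2\leq1,\qquad\bE|\partial^\alpha\tilde p(x)|^2\leq(C\kappa)^{2|\alpha|}.
\]
The average of $\bE\,\tilde p(x)^2$ over $[0,q)^m$ is $\dim E'/\dim V_{\kappa q}\geq1-C_r\eta\kappa^{-m}$.

Choose $x$ uniformly in $[0,q)^m$, independently of $p$. The variance of $\tilde p$ at $x$ is at least $\frac12$, except with probability $2C_r\eta\kappa^{-m}$. So
\[
\bP\bigl[|\tilde p(x)|\leq\kappa^{1/2}\bigr]\leq C\kappa^{1/2}+2C_r\eta\kappa^{-m}.
\]
By the Sobolev and Markov inequalities,
\[
\bP\bigl[\|\nabla\tilde p\|_{C^1(x+[-2,2]^m)}>\kappa^{3/4}\bigr]\leq C\kappa^{1/4}.
\]
Call a unit lattice cube \emph{good} if it contains a point $x$ at which neither event occurs. Choose $\kappa$ small and then $\eta$ small, so that the expected proportion of bad cubes is at most $\ve/8$. Then some realization of $p$ has $\|p\|\leq2$ and at least $(1-\ve/4)q^m$ good cubes.

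On the unit neighborhood of a good cube, $\tilde p/\tilde p(x)$ is within $C\kappa^{1/4}$ of $1$ in the $C^2$-norm. Take $\kappa$ small in terms of $h$. Then every nondegenerate critical point of $h$ in a good cube gives a nearby critical point of $\tilde ph$. These points are distinct, and their Hessian determinants are at least $c(h)\kappa^{m/2}$ in absolute value.

Thus $g(\theta)=p(\theta)h(q\theta)\in E$ has bounded norm and at least $(1-\ve/2-o(1))K$ real critical points with $|\det\nabla^2g|\geq1$. Each good cube contributes the same number. So the proportion within $1/A_0$ of a coordinate hyperplane is $O(1/A_0+1/q)$. Take $A_0$ large.
\end{proof}

\subsection*{Step 2. From one polynomial to most polynomials}
We detect regularity by means of the $2m+1$ \emph{test functions}
\begin{equation}\label{test}
\varphi(f,z)=\det\nabla^2f(z),\qquad e^{2\pi\ii\lceil\nu\rceil z_i},\qquad(\sin\pi z_i)^{2\lceil\log\nu\rceil}.
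\end{equation}
Each is a polynomial of degree at most $m$ in $f$, and a Laurent polynomial of degree $O(\nu)$ in the variables $e^{2\pi\ii z_i}$. If all of them satisfy $\bigl|\log|\varphi|\bigr|<A'\log\nu$ at a critical point, then that point is $A$-regular, with $A$ depending only on $A'$.

\begin{lemma}\label{l:elim}
For each test function $\varphi$ there are polynomials $\pi_0,\dotsc,\pi_d$ on $V\otimes\bC$, of degrees at most $C\nu^m$, such that $\pi_d$ has no zeros on $\Omega$ and
\[
\sum_{k=0}^d\pi_k(f)y^k=\pi_d(f)\prod_{\nabla f(z)=0}\bigl(y-\varphi(f,z)\bigr),\qquad f\in\Omega .
\]
\end{lemma}

\begin{proof}
The coefficients of the product are regular functions on $\Omega$. Let $\pi_d$ be their least common denominator. It has no zeros on $\Omega$. The resulting polynomials $\pi_k$ have no common factor, so their common zero set has codimension at least $2$.

Let $D$ be their maximal degree. Take a generic complex line $f_\tau=f_0+\tau f_1$, with $f_0\in\Omega$, that misses this common zero set. It leaves $\Omega$ at finitely many values of $\tau$. For generic $y$, the polynomial $\sum_k\pi_k(f_\tau)y^k$ has degree $D$ in $\tau$, and all its roots satisfy $\tau\neq0$ and $f_\tau\in\Omega$.

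The multiplicity of such a root is the total multiplicity of the solutions $(\tau,z)$ above it of
\[
\nabla f_\tau(z)=0,\qquad\varphi(f_\tau,z)=y .
\]
These solutions are isolated. The $m+1$ equations have exponents in $[0,m]\times[-C\nu,C\nu]^m$. The Bernstein--Kouchnirenko theorem gives $D=O(\nu^m)$.
\end{proof}

We will use the Remez inequality of Brudnyi and Ganzburg \cite{BG}. Let $\mathcal B\subset\bR^k$ be a convex body, $S\subset\mathcal B$ a measurable set, and $\pi$ a polynomial of degree at most $D$. Then
\begin{equation}\label{remez}
\sup_{\mathcal B}|\pi|\leq\Bigl(\frac{4k\vol(\mathcal B)}{\vol(S)}\Bigr)^D\sup_S|\pi| .
\end{equation}
Complex coefficients are allowed, as one sees by applying the real case to $\re(e^{\ii t}\pi)$.

\begin{lemma}\label{l:slice}
For every $\ve>0$ there is an $\eta>0$ such that for every $a\geq m$ there is an $A$ with the following property. Let $W\subset V$ be an affine subspace of codimension at most $\eta\nu^m$ which meets $\Omega$. Let $f$ be a Gaussian vector in $W$ with mean $w$ and covariance $\sigma^2$ times the identity, where $\|w\|\leq\nu^a$ and $\nu^{-a}\leq\sigma\leq1$. Then
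\[
\bE\bigl[K-R_A(f)\bigr]\leq\ve K .
\]
\end{lemma}

It is essential in Step 4 that $\eta$ does not depend on $a$.

\begin{proof}
Put $\ve'=\ve/(4m+4)$. Take $\eta,A_0,g$ from Lemma \ref{l:start}, applied with $\ve'$ to the direction of $W$. In this proof the constants $C$ may depend on $\ve$ and $a$, but not on $W$ or on the number $T$ below.

Let $\mathcal B_1$ be the unit ball of $W$ centered at $w+\nu^{a'}g$. If $a'$ is a large constant, (\ref{sup}) and Lemma \ref{l:pert} give $R_{2A_0}(\nu^{-a'}u)\geq(1-\ve')K$ for all $u\in\mathcal B_1$. Hence every $u\in\mathcal B_1$ has at least $(1-\ve')K$ critical points at which all test functions satisfy $\bigl|\log|\varphi|\bigr|\leq C\log\nu$.

Let $\mathcal B$ be a ball of $W$ with center $w$ and radius $\nu^C$ which contains $\mathcal B_1$ and $W\cap\overline B(w,\nu^m)$.

Fix a test function $\varphi$ and a number $T>0$. For $u\in\Omega$ put
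\[
\Lambda(u):=\sum_{\nabla u(z)=0}\Bigl(T-\bigl|\log|\varphi(u,z)|\bigr|\Bigr)_+ .
\]
By the choice of $\mathcal B_1$,
\begin{equation}\label{B1}
\Lambda(u)\geq(1-\ve')KT-C\nu^m\log\nu,\qquad u\in\mathcal B_1\cap\Omega .
\end{equation}

We now show that $\Lambda(f)$ is unlikely to be much smaller. Let
\[
H_t(u):=\max_k\bigl(\log|\pi_k(u)|+kt\bigr),\qquad H_t^*:=\max_{\mathcal B}H_t .
\]
The number $H_t^*$ is finite because $W$ meets $\Omega$. The polynomial $\sum_k\pi_k(u)e^{kt}y^k$ has logarithmic Mahler measure
\[
\log|\pi_d(u)|+\sum_z\max\bigl(t,\log|\varphi(u,z)|\bigr).
\]
For a polynomial of degree $d$, the Mahler measure and the largest coefficient agree up to a factor $2^d$. Also $\max(T,x)+\max(-T,x)-2\max(0,x)=(T-|x|)_+$. Therefore
\begin{equation}\label{tent}
\bigl|\Lambda-(H_T+H_{-T}-2H_0)\bigr|\leq4d\quad\text{on }\Omega .
\end{equation}

Let $\mathcal B'\subset\mathcal B$ be any ball of $W$ of radius at least $\nu^{-a}$. We claim that, for each $t$,
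\begin{equation}\label{most}
H_t\geq H_t^*-C\nu^m\log\nu\quad\text{on a subset of $\mathcal B'$ of relative volume }\geq1-1/\nu .
\end{equation}
Choose $k$ and a point of $\mathcal B$ at which $\log|\pi_k|+kt=H_t^*$. Apply (\ref{remez}) on a line through this point and the center of $\mathcal B'$. This gives $\sup_{\mathcal B'}|\pi_k|\geq\nu^{-C\nu^m}\sup_{\mathcal B}|\pi_k|$. Then apply (\ref{remez}) in $\mathcal B'$ to a sublevel set of $|\pi_k|$. Since $\dim W=O(\nu^m)$, we obtain (\ref{most}).

By (\ref{most}) with $\mathcal B'=\mathcal B_1$, there is a $u\in\mathcal B_1\cap\Omega$ with $H_0(u)\geq H_0^*-C\nu^m\log\nu$. Since $H_{\pm T}(u)\leq H^*_{\pm T}$, (\ref{B1}) and (\ref{tent}) give
\[
H_T^*+H_{-T}^*-2H_0^*\geq(1-\ve')KT-C\nu^m\log\nu .
\]

The law of $f$ is a mixture of uniform distributions on balls of $W$ with center $w$ and radius $\sigma\rho$. Here $\rho^2$ has the $\chi^2$ distribution with $\dim W+2$ degrees of freedom, so $1\leq\rho\leq\nu^m$ with probability $1-o(1)$. Apply (\ref{most}) to these balls with $t=\pm T$, and use $H_0\leq H_0^*$ on $\mathcal B$. We find that, with probability $1-o(1)$,
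\[
\Lambda(f)\geq(1-\ve')KT-C\nu^m\log\nu .
\]

Now take $T=A'\log\nu$, with $A'$ so large that the right side is at least $(1-2\ve')KT$. The sum $\Lambda(f)$ has $d\leq K$ terms, each at most $T$. So at least $(1-2\ve')K$ critical points satisfy $\bigl|\log|\varphi|\bigr|<T$.

Do this for each of the $2m+1$ test functions. With probability $1-o(1)$, uniformly in $W,w,\sigma$, we get $R_A(f)\geq(1-(4m+2)\ve')K$ for a suitable $A$. The lemma follows.
\end{proof}

\subsection*{Step 3. An exponential bound}
Let $\gamma$ be a Gaussian measure on $V$ with covariance $\sigma^2$ times the identity. For an affine subspace $W$, let $\gamma_W$ be the probability measure on $W$ whose density is proportional to that of $\gamma$. For $\underline z=(z^1,\dotsc,z^j)\in(\bT^m_\bC)^j$ put $\mathsf H_f(\underline z)=(\nabla^2f(z^i))_{i\leq j}$ and
\begin{gather*}
E(\underline z):=\{u\in V;\ \nabla u(z^i)=0,\ \forall i\},\\
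W(\underline z,f):=\{u\in E(\underline z);\ \mathsf H_u(\underline z)=\mathsf H_f(\underline z)\}.
\end{gather*}
If $f\in E(\underline z)$, then $W(\underline z,f)$ is an affine subspace through $f$, of codimension at most $jm(m+3)$. It is determined by $\underline z$ and $\mathsf H_f(\underline z)$.

The next lemma is a version of the Kac--Rice formula. It needs no nondegeneracy of the joint law of the gradients, and the points $z^i$ may coincide.

\begin{lemma}\label{l:palm}
Let $\Phi$ and $U$ be nonnegative Borel functions. Then
\[
\int\sum_{\underline z}\Phi(\underline z,\mathsf H_f(\underline z))\,U(f)\,\gamma(df)
=\int\sum_{\underline z}\Phi(\underline z,\mathsf H_f(\underline z))\Bigl(\int U\,d\gamma_{W(\underline z,f)}\Bigr)\gamma(df),
\]
where $\underline z$ runs over all $j$-tuples of nondegenerate complex critical points of $f$.
\end{lemma}

\begin{proof}
The function $\dim E(\underline z)$ is semialgebraic on $(\bC^*)^{mj}$. Partition this space into finitely many real submanifolds $\Sigma$ on each of which it is constant. It suffices to treat the terms with $\underline z\in\Sigma$.

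The spaces $E(\underline z)$ form a vector bundle over $\Sigma$. Let $\mathcal E$ be the open subset of its total space where all the Hessians $\nabla^2f(z^i)$ are invertible. A tangent vector $(\dot{\underline z},\dot f)$ to $\mathcal E$ satisfies
\begin{equation}\label{tang}
\nabla\dot f(z^i)=-\nabla^2f(z^i)\,\dot z^i,\qquad i=1,\dotsc,j .
\end{equation}
So the projection $\mathcal E\to V$ is an immersion. If $\dim\mathcal E<\dim V$, its image is null and $\Sigma$ contributes to neither side.

Otherwise the dimensions are equal. Give $\mathcal E$ the measure obtained from a volume density on $\Sigma$ and Lebesgue measure on the fibers. The Jacobian of the projection is then the absolute determinant of the map
\[
T_{\underline z}\Sigma\to V/E(\underline z),\qquad\dot{\underline z}\mapsto\dot f .
\]
By (\ref{tang}) it is a function $\mathcal J$ of $\underline z$ and $\mathsf H_f(\underline z)$ alone. Let $p$ be the density of $\gamma$, and set $\mathcal J=0$ where some Hessian is singular. By the area formula, the contribution of $\Sigma$ to the left side is
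\[
\int_\Sigma\int_{E(\underline z)}(\Phi\mathcal J)(\underline z,\mathsf H_f(\underline z))\,U(f)\,p(f)\,df\,d\underline z .
\]
The space $E(\underline z)$ is a union of parallel affine subspaces $W(\underline z,f)$, and $\Phi\mathcal J$ is constant on each of them. By Fubini's theorem we may replace $U$ on each subspace $W$ by its $\gamma_W$-average. Applying the area formula in reverse gives the right side.
\end{proof}

\begin{lemma}\label{l:exp}
For every $\ve>0$ there is a $c>0$ such that for every $a\geq m$ there is an $A$ with
\[
\bP\bigl[R_A(f_0+\sigma\xi_\nu)<(1-\ve)K\bigr]\leq e^{-c\nu^m}
\]
for all $f_0\in V$ with $\|f_0\|\leq\nu^a$ and all $\sigma\in[\nu^{-a},1]$.
\end{lemma}

\begin{proof}
Take $\eta$ and $A$ from Lemma \ref{l:slice}, applied with $\ve/4$ and $a+1$. Let $f=f_0+\sigma\xi_\nu$, and let $\gamma$ be its law. Call a nondegenerate complex critical point \emph{irregular} if it is not $A$-regular. This property depends only on the point and the Hessian there. The number $U(f)$ of irregular points satisfies $U\leq K-R_A$.

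Call an affine subspace \emph{accessible} if it meets both $\Omega$ and the ball $\overline B(f_0,\nu^m)$. If $W$ is accessible, the mean of $\gamma_W$ has norm at most $\nu^{a+1}$. If in addition its codimension is at most $\eta\nu^m$, then Lemma \ref{l:slice} gives $\int U\,d\gamma_W\leq\ve K/4$.

Let $m_j$ be the expected number of $j$-tuples $\underline z$ of irregular points for which $W(\underline z,f)$ is accessible. Thus $m_0=1$. Dropping the last point of a tuple enlarges $W(\underline z,f)$, so it preserves accessibility. Lemma \ref{l:palm} therefore gives
\[
m_{j+1}\leq\frac{\ve K}4\,m_j,\qquad 0\leq j\leq k:=\Bigl\lfloor\frac{\eta\nu^m}{m(m+3)}\Bigr\rfloor .
\]
If $f\in\Omega$ and $\|\xi_\nu\|\leq\nu^m$, then every $W(\underline z,f)$ is accessible, since it contains $f$. Hence
\[
\bE\bigl[U(f)^k;\ \|\xi_\nu\|\leq\nu^m\bigr]\leq m_k\leq(\ve K/4)^k .
\]
If $f\in\Omega$ and $R_A(f)<(1-\ve)K$, then $U(f)=d-R_A(f)\geq\ve K/2$, by (\ref{dnu}). So the probability in question is at most
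\[
2^{-k}+\bP[\|\xi_\nu\|>\nu^m]\leq2^{-k}+e^{-\nu^{2m}/5}.
\]
This is at most $e^{-c\nu^m}$, with $c$ depending only on $\eta$ and $m$.
\end{proof}

\subsection*{Step 4. Amplification}
Fix $\ve$ and $L$. Take $c$ from Lemma \ref{l:exp}, and an integer $J$ with $cJ>L+1$. We choose numbers $a_j$ and $A_j$ recursively, starting with $a_1=m+1$.

Given $a_j$, let $A_j\geq m+1$ be a constant provided by Lemma \ref{l:exp} for $a=a_j$. By (\ref{sup}) we can then choose $a_{j+1}>a_j$ so large that
\begin{equation}\label{scale}
h\in V,\ \ \|h\|\leq J\nu^{m-a_{j+1}}\quad\Longrightarrow\quad\sup_{D_{A_j}}|h|\leq\nu^{-B(A_j)} .
\end{equation}

Put $\sigma_j=\nu^{-a_j}$ for $2\leq j\leq J$, and define $\sigma_1>0$ by $\sum_j\sigma_j^2=1$. Let $\xi^1,\dotsc,\xi^J$ be independent copies of $\xi_\nu$, and set $S_j=\sum_{i\leq j}\sigma_i\xi^i$. Then $S_J$ has the law of $\xi_\nu$.

By Lemma \ref{l:exp}, the event
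\[
\mathcal A_j=\bigl\{\|S_{j-1}\|\leq\nu^{m+1},\ R_{A_j}(S_j)<(1-\ve)K\bigr\}
\]
has conditional probability at most $e^{-c\nu^m}$, given $\xi^1,\dotsc,\xi^{j-1}$. Hence $\bP[\bigcap_j\mathcal A_j]\leq e^{-cJ\nu^m}$.

Suppose that $\|\xi^i\|\leq\nu^m$ for all $i$, and that some $\mathcal A_j$ fails. All the partial sums then have norm at most $\nu^{m+1}$, so $R_{A_j}(S_j)\geq(1-\ve)K$. By (\ref{scale}), Lemma \ref{l:pert} applies to $f=S_j$ and $u=S_J$. It gives $R_{2A_j}(S_J)\geq(1-\ve)K$.

With $A=2\max_{j\leq J}A_j$ we conclude that
\[
\bP\bigl[R_A(\xi_\nu)<(1-\ve)K\bigr]\leq e^{-cJ\nu^m}+Je^{-\nu^{2m}/5}\leq e^{-L\nu^m}.
\]
This proves Proposition \ref{p:key}. \qed

\section*{Notation}
\begin{itemize}
\item $\ii=\sqrt{-1}$, and $e_1,\dotsc,e_m$ is the standard basis of $\bR^m$.
\item $\lan x\ran=(1+|x|^2)^{1/2}$ and $t_+=\max(t,0)$.
\item $B(x,\rho)$ and $\overline B(x,\rho)$ are the open and closed balls with center $x$ and radius $\rho$.
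\item $\|\cdot\|$ is the $L^2$-norm of a function or the operator norm of a linear map.
\item $\widehat u(\eta)=\int e^{-2\pi\ii\lan\eta,x\ran}u(x)\,dx$.
\item $O(\ell^{-\infty})$ denotes a quantity which is $O(\ell^{-t})$ for every $t$.
\item The constants $C,c>0$ may change from line to line and may depend on $M$ and $P$. They never depend on $\nu$.
\end{itemize}

\end{document}
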